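\documentclass[a4paper,12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,mathrsfs,enumerate}

\newtheorem{dfn}{Definition}
\newtheorem{thrm}[dfn]{Theorem}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\XD}{X\backslash D}
\newcommand{\scal}{\mathbf{s}}
\newcommand{\sbar}{\overline{\scal}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\head}[1]{\medskip\noindent\textit{#1. ---}}

\title{\large POINCAR\'E TYPE METRICS OF CONSTANT SCALAR CURVATURE\\ AT NORMAL CROSSINGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
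Let $D$ be a simple normal crossing divisor in a compact K\"ahler manifold $X$, with $K_X+D$ ample. We prove that every K\"ahler class close to $c_1(K_X+D)$ contains a Poincar\'e type metric of constant scalar curvature on $\XD$, and we determine its asymptotics along strata of any codimension. In contrast with the smooth divisor case and the K\"ahler-Einstein case, this metric need not be asymptotically a product. Its cusp coefficients are the partial derivatives of an explicit solution of a Hamilton-Jacobi equation on the cone over the dual complex of $D$, and they exhibit shocks and rarefaction fans. Product asymptotics hold exactly when the mean scalar curvatures of the strata satisfy an additivity relation.
\end{abstract}

\section*{Introduction}

When a compact K\"ahler manifold has ample canonical bundle, its K\"ahler-Einstein metric can be deformed into a constant scalar curvature metric in each nearby K\"ahler class, by the implicit function theorem \cite{ls}. This is the first step of an existence theory which now covers arbitrary polarisations \cite{cc,tru}. On the complement of a divisor, the corresponding objects are metrics with cusps. They are expected to describe degenerations of the compact problem \cite{sze,aas}; see \cite{tz} for a recent example.

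Let $D=\sum_{j=1}^N D_j$ be a simple normal crossing divisor in a compact K\"ahler manifold $(X,\omega_X)$ of dimension $m$. Write $D_j=\{\sigma_j=0\}$, and choose hermitian norms so that
\[
 t_j:=\log\big(-\log|\sigma_j|^2\big)\geq 1 .
\]
Our conventions are $dd^c=i\partial\bar\partial$, $\Delta_\omega=\tr_\omega dd^c$ and $\scal(\omega)=\tr_\omega\varrho(\omega)$, where $\varrho$ is the Ricci form.

\begin{dfn}
A K\"ahler form $\omega=\omega_X+dd^c\Phi$ on $\XD$ is \textbf{of Poincar\'e type and of class $[\omega_X]$} if $\Phi=\cO(\sum t_j)$ and if, in coordinates where $D=\{z^1\cdots z^k=0\}$, it is quasi-isometric to
\[
 \sum_{j\leq k}\frac{i\,dz^j\wedge d\bar z^j}{|z^j|^2\log^2|z^j|^2}+\sum_{j>k}i\,dz^j\wedge d\bar z^j ,
\]
with $d\Phi$ bounded at any order for this model.
\end{dfn}

A \emph{stratum} is a connected component $Y$ of some $D_I=\bigcap_{j\in I}D_j$, with $D_\varnothing=X$. We set $Y^\circ=Y\backslash\bigcup_{l\notin I}D_l$ and $t_I=(t_j)_{j\in I}$. If $n=\dim Y$, Poincar\'e type metrics of class $[\omega_X]|_Y$ on $Y^\circ$ have mean scalar curvature
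\[
 \sbar_Y=-2\pi n\,\frac{c_1(K_X+D)\cdot[\omega_X]^{n-1}\cdot Y}{[\omega_X]^n\cdot Y},
 \qquad\text{and we put}\qquad c_Y:=\sbar_Y-\sbar_X
\]
(with $\sbar_Y=0$ for a point).

Auvray showed that a Poincar\'e type metric of constant scalar curvature can exist only if all the $c_{D_j}$ are positive \cite{auv2}, and extended this constraint to extremal metrics in terms of Futaki characters \cite{auv4}. When $D$ is smooth, he proved that the metric is asymptotic to the product of a metric on $D_j$ and a cusp with coefficient $2/c_{D_j}$ \cite{auv3}. He left open what happens when the components of $D$ meet; see \cite[\S3.2]{auv4} and the introduction of \cite{auv3}. This article treats both existence and asymptotics in the presence of crossings.

\head{Results}
If $K_X+D$ is ample, $\XD$ has a K\"ahler-Einstein metric of Poincar\'e type \cite{kob,ty}, and each K\"ahler class contains at most one Poincar\'e type metric of constant scalar curvature (\cite{auv1}, or \cite{che} if $D=0$).

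\begin{thrm}\label{thm_ex}
Assume that $K_X+D$ is ample. There is an open cone $\mathcal U\subset H^{1,1}(X,\R)$, containing $c_1(K_X+D)$, such that every class $[\omega_X]\in\mathcal U$ contains a Poincar\'e type metric $\omega=\omega_X+dd^c\Phi$ of constant scalar curvature on $\XD$.
\end{thrm}

The theorem applies to the strata as well. After shrinking $\mathcal U$, each $Y^\circ$ therefore has a unique such metric $\omega_Y$ of class $[\omega_X]|_Y$. We may also assume $c_Y>0$ for $Y\neq X$, since $c_Y=|I|$ in the class $2\pi c_1(K_X+D)$.

To describe $\omega$ near $D$, we attach to each stratum $Y\subset D_I$ a function $u_Y$ on the closed orthant $\R_+^I$, starting from $u_X=0$. On the face $\{t_j=0\}$, it is the function of the component of $D_{I\backslash\{j\}}$ containing $Y$. In the interior,
\begin{equation}\label{eq_u}
 u_Y(t)=\sup_{t'\in\partial\R_+^I,\ t'\leq t}\Big[u_Y(t')+\frac{2}{c_Y}\Big(\sum_{j\in I}\sqrt{t_j-t'_j}\Big)^2\Big],
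\end{equation}
where $t'\leq t$ is meant coordinatewise. Thus $u_Y$ is computed from intersection numbers. It is homogeneous of degree one and semialgebraic, hence real analytic off a cone of positive codimension.

Let $\mathbb H=\{\operatorname{Re}w>0\}$. On $\mathbb H^I$, set $\tau_j=\log\operatorname{Re}w^j$ and $\varpi_j=-dd^c\tau_j$; this is the standard cusp metric lifted to $\mathbb H$, and its scalar curvature is $-2$. Given $T^\nu\in\R^I$ with all coordinates tending to $+\infty$, we examine the region $\{t_I\approx T^\nu\}$ near $Y^\circ$ through the maps
\begin{equation}\label{eq_Pi}
 \Pi_\nu(w,z')=\Big(\big(\exp(-\tfrac12e^{T_j^\nu}w^j)\big)_{j\in I},\,z'\Big),
\end{equation}
written in local coordinates $((z^j)_{j\in I},z')$ such that $D_j=\{z^j=0\}$. Subsequential $C^\infty_{\rm loc}$ limits of $\Pi_\nu^*\omega$ are metrics on $\mathbb H^I\times Y^\circ$, which we call \emph{limits of $\omega$ along $Y$}.

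\begin{thrm}\label{thm_as}
If $\mathcal U$ is small enough, the following hold for every stratum $Y\neq X$.
\begin{enumerate}[(i)]
\item Near each point of $Y^\circ$, $\ \Phi=-u_Y(t_I)+o(|t_I|)$ as $|t_I|\to\infty$.
\item Suppose that $T^\nu/|T^\nu|\to e$, and that $u_Y$ is $C^1$ on a neighbourhood of $e$ in $\R_+^I$. Then
\[
 \Pi_\nu^*\omega\longrightarrow\sum_{j\in I}\frac{\partial u_Y}{\partial t_j}(e)\,\varpi_j+\omega_Y .
\]
\item Suppose that $T^\nu/|T^\nu|\to e$, with $e$ any interior point of $\R_+^I$. Then every limit is of the form $\omega_X|_Y+dd^c\Phi_\infty(\tau,z')$, and $-\nabla_\tau\Phi_\infty$ takes its values in $\partial u_Y(e)$.
\end{enumerate}
\end{thrm}

Here $\partial u(e)$ is the generalised gradient, that is, the convex hull of the limits of $\nabla u$ at points tending to $e$. Formula \eqref{eq_u} is the Hopf-Lax formula for the viscosity solution \cite{cl} of
\begin{equation}\label{eq_HJ}
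 c_Y-\sum_{j\in I}\frac{2}{\partial u/\partial t_j}=0 ,
\end{equation}
and this equation says that the product in \textit{(ii)} has scalar curvature $\sbar_X$. Along a smooth divisor it determines the cusp coefficient. At a crossing it is a single relation between several coefficients, which are then free to vary.

Call $\omega$ \emph{asymptotically a product} if there are constants $a_1,\dots,a_N>0$ such that every limit along every stratum $Y$ is the sum of $\sum_{j\in I}a_j\varpi_j$ and a metric on $Y^\circ$.

\begin{crl}\label{cor}
The metric $\omega$ is asymptotically a product if and only if $c_Y=\sum_{j\in I}c_{D_j}$ for every stratum $Y\subset D_I$. This condition fails for classes arbitrarily close to $c_1(K_X+D)$ on some pairs with $X=\mathbb P^1\times\mathbb P^1$.
\end{crl}

For instance, let $Y$ be a component of $D_1\cap D_2$. If $c_Y>c_{D_1}+c_{D_2}$, the cusp coefficients jump across a ray of the $(t_1,t_2)$-quadrant. If $c_Y<c_{D_1}+c_{D_2}$, there is an open sector in which they are
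\[
 \frac2{c_Y}\Big(1+\sqrt{t_2/t_1}\Big)\quad\text{and}\quad\frac2{c_Y}\Big(1+\sqrt{t_1/t_2}\Big).
\]
These are the shock and the rarefaction fan of a Riemann problem. The same formulas describe the hydrodynamic limit of the totally asymmetric exclusion process \cite{ros,ps}.

Product asymptotics for the K\"ahler-Einstein metric go back to \cite{sch,wu,rz}. For smooth $D$, the linear theory of Poincar\'e type extremal metrics is due to Sektnan \cite{sek}; see \cite{aoi,fen} for further constructions. The explicit toric examples of \cite{aas} include complete extremal metrics which are not of Poincar\'e type, whereas the phenomenon found here takes place within the Poincar\'e class. By Corollary \ref{cor}, Theorem \ref{thm_ex} cannot be obtained by perturbation in a space of asymptotically product metrics. Our main tool is instead a maximum principle for the linearised scalar curvature equation, although this equation has order four. It holds near the K\"ahler-Einstein metric and can fail far from it (Remark \ref{rmk}); we make no claim about classes outside $\mathcal U$.

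We write the equation as a second order system, in the spirit of \cite{cc}. From the theory of Hamilton-Jacobi equations we borrow the vanishing discount approximation \cite{lpv}, the perturbed test function method \cite{eva}, and Bernstein's idea of maximising a function of the gradient.

\head{Organisation of the article}
Part \ref{p1} sets up the analysis near $D$ and proves the maximum principle (Proposition \ref{prop_mp}). Part \ref{p2} derives Theorem \ref{thm_ex} from a gradient estimate, whose main ingredient is Lemma \ref{lem_bar}. In Part \ref{p3} we show that rescalings of $\Phi$ solve \eqref{eq_HJ} in the limit, the key step being Lemma \ref{lem_key}, and we deduce Theorem \ref{thm_as} and Corollary \ref{cor}.

\medskip
\textbf{\textit{From now on $K_X+D$ is ample. By scaling, it suffices to consider classes close to $2\pi c_1(K_X+D)$.}}

\section{A maximum principle near the K\"ahler-Einstein metric}\label{p1}

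\subsection{Analysis near the divisor}\label{s_an}

\head{Reminder: the K\"ahler-Einstein metric}
Choose a smooth volume form $dV$ on $X$ such that $\omega_K=dd^c\log(dV/\prod|\sigma_j|^2)$ extends to a K\"ahler form in $2\pi c_1(K_X+D)$. By \cite{kob,ty}, there is a function $\varphi_0$, bounded at any order, such that $\omega_0=\omega_K+dd^c(\varphi_0-2\sum t_j)$ is of Poincar\'e type and
\begin{equation}\label{eq_KE}
 \omega_0^m=e^{\varphi_0-2\sum t_j}\,dV/\textstyle\prod|\sigma_j|^2 .
\end{equation}
Hence $\varrho(\omega_0)=-\omega_0$. Norms, covariant derivatives and the distance $d$ refer to $\omega_0$.

Each $x\in\XD$ is the centre of a \emph{quasi-coordinate chart}. It is obtained by writing $z^i=\exp(-\frac12e^{T_i}w^i)$ for the coordinates defining $D$, where $e^{T_i}=-\log|z^i(x)|^2$ and, after a rotation, $w^i$ ranges over a fixed disc centred at $1$. In these charts $\omega_0$ is uniformly equivalent to the Euclidean metric and has uniformly bounded derivatives. Local elliptic estimates are therefore uniform. H\"older spaces are defined with these charts.

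\head{Weights}
In this part, $\omega$ is any K\"ahler metric with $\|\omega-\omega_0\|_{C^1}\leq\delta$, and $\Delta=\Delta_\omega$. The number $\delta\leq\frac12$ will be decreased finitely many times. Constants $C$ do not depend on $\delta$ or $\omega$.

Since $\omega_0$ has bounded curvature, for each $x_0$ there is a smooth function $r$ with $d(x_0,\cdot)\leq r\leq d(x_0,\cdot)+C$ and $|dr|+|\nabla^2r|\leq C$ \cite{tam}. Fix $\kappa>0$ so small that $|\Delta e^{k r}|\leq\frac18e^{kr}$ for $0\leq k\leq2\kappa$, and set
\[
 |F|_{k,x_0}=\sup_x\ e^{-\kappa d(x_0,x)}\sum_{i\leq k}|\nabla^iF|(x).
\]
The barrier $e^{2\kappa r}$ gives a comparison principle: if $g=\cO(e^{\kappa r})$ and $(1-\Delta)g\geq0$, then $g\geq0$. By exhaustion, the barrier $e^{\kappa r}$ and Schauder estimates, the operator $G=(1-\Delta)^{-1}$ is well defined and $|GF|_{2,x_0}\leq C|F|_{1,x_0}$. As $G1=1$, applying this to $F-F(x_0)$ gives
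\begin{equation}\label{eq_G}
 |dd^cGF|_{0,x_0}\leq C\,|dF|_{0,x_0}.
\end{equation}

A positive function $h$ is \emph{temperate} if $|d\log h|\leq\kappa$. Then $|h|_{0,x}=h(x)$ for all $x$, so the estimates above preserve pointwise bounds by $h$. Sums of temperate functions are temperate. We fix $a\in(0,\frac12]$ such that $e^{\alpha t_j+\alpha't_l}$ is temperate for $|\alpha|,|\alpha'|\leq2a$, and such that $a\tr_\omega(i\partial t_j\wedge\bar\partial t_j)\leq\frac18$.

\head{Limits along a stratum}
Let $Y\subset D_I$ be a stratum and $\Pi_\nu$ be as in \eqref{eq_Pi}. Two choices of coordinates give maps whose mutual distance tends to $0$ locally uniformly on $\mathbb H^I\times Y^\circ$, because the circles around $D_j$ have length $\cO(e^{-t_j})$. Consequently, if the $dF_\nu$ are uniformly bounded at any order, then up to constants and a subsequence the $F_\nu\circ\Pi_\nu$ converge in $C^\infty_{\rm loc}$ to a globally defined function of $(\tau,z')\in\R^I\times Y^\circ$. In this sense $t_j-T_j^\nu\to\tau_j$ for $j\in I$, while the other $t_l$, and smooth forms on $X$, converge to their restrictions to $Y$. If $x_\nu$ tends to a point of $Y^\circ$ and $T^\nu=t_I(x_\nu)$, these limits describe what happens on balls of any fixed radius around $x_\nu$.

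Fix coordinates centred at a point of $Y^\circ$ and a small $c>0$. For $t\in\R^I_+$, let $x_Y(t)$ be the point $z^j=c\exp(-\frac12e^{t_j})$, $z'=0$. The map $x_Y$ is Lipschitz. Since $Y^\circ$ is connected, any $x$ near a given compact subset of $Y^\circ$ is at bounded distance from $x_Y(t_I(x))$. Likewise, if $Y$ is contained in a stratum $Y'\subset D_{I'}$, then $x_Y$ and $x_{Y'}$ are at bounded distance on the face $\R_+^{I'}$.

\subsection{Approximate dilations of the cusps}

Translation in $\tau_j$ is an automorphism of $\mathbb H^I\times Y^\circ$. The next lemma provides a substitute on $\XD$. The underlying local vector field is the one used in \cite{auv3}.

\begin{lem}\label{lem_Z}
For each $j$ there is a vector field $Z_j$ on $\XD$, bounded at any order, which converges to $\partial/\partial\tau_j$ along the strata contained in $D_j$. Moreover, each quasi-coordinate chart carries a real holomorphic vector field $Z'$, uniformly bounded, such that on a slightly smaller chart:
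\begin{enumerate}[(a)]
\item $\|Z'F-Z_jF\|_{C^k}\leq C_ke^{-t_j}\|dF\|_{C^{k+1}}$ for every function $F$ on $\XD$;
\item $\mathcal L_{Z'}\theta=\cO(e^{-t_j})$ at any order, for every smooth closed $(1,1)$-form $\theta$ on $X$;
\item $Z_j\varphi_0$, $\mathcal L_{Z'}\omega_0$ and $\Delta_{\omega_0}t_j+\frac12$ are $\cO(e^{-2at_j})$ at any order.
\end{enumerate}
\end{lem}

\head{Proof}
Cover $D_j$ by polydiscs in which it is $\{z^j=0\}$. Define $Z_j$ by gluing the fields $\frac12\log|z^j|^2\,(z^j\partial_{z^j}+\bar z^j\partial_{\bar z^j})$ with a partition of unity on $X$. In a quasi-coordinate chart with $w^j=\alpha+i\beta$, such a field is $\alpha\partial_\alpha$. A change of coordinates modifies $\log|z^j|^2$ by a smooth function, and $z^j\partial_{z^j}$ by $z^j$ times a holomorphic field tangent to $D$. Hence $Z_j=\alpha\partial_\alpha+\cO(e^{-t_j})$ at any order.

Where $t_j$ is bounded we take $Z'=0$. Elsewhere we take $Z'=\alpha\partial_\alpha+\beta\partial_\beta$. A function $F$ on $\XD$ is periodic in $\beta$, with period $\cO(e^{-t_j})$. Thus $\partial_\beta F$ and its derivatives have mean zero on each period, which gives \textit{(a)}.

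If $g$ is smooth on the polydisc, or if $g=t_l$ with $l\neq j$, then $\partial_{w^j}g=\cO(e^{-t_j})$ at any order. Applied to a local potential of $\theta$, this gives \textit{(b)}. Note also that $t_j=T_j+\log\alpha+\cO(e^{-t_j})$ at any order.

Let $e^\rho$ be the density of $\omega_0^m$ in the chart. By \eqref{eq_KE}, $\omega_0=dd^c\rho$, and up to a constant $\rho=g+\varphi_0-2\sum t_l$ with $g$ smooth on the polydisc. The Lie derivative of $\omega_0^m$ along $Z'$ gives $\Delta_{\omega_0}(Z'\rho)=Z'\rho+2$. So $Z'\rho+2=Z_j\varphi_0+\cO(e^{-t_j})$ is annihilated by $1-\Delta_{\omega_0}$. It follows that $(1-\Delta_{\omega_0})Z_j\varphi_0=\cO(e^{-t_j})$ on $\XD$ at any order. Since $e^{-2at_j}$ is temperate, $Z_j\varphi_0=\cO(e^{-2at_j})$ at any order.

The same bound then holds for $\mathcal L_{Z'}\omega_0=dd^c(Z'\rho)$ and for $\partial_{w^j}(\rho+2\log\alpha)$. Up to this error, the $j$-th row and column of $\omega_0$ are those of $-2dd^c\log\alpha$, and this gives the last assertion. \cqfd

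For $\delta$ small we therefore have $\Delta t_j\leq-\frac14$ on $\{t_j\geq T_0\}$, for some $T_0$. For $J\subset\{1,\dots,N\}$, the temperate function $V_J=1+\sum_{l\in J}e^{at_l}$ then satisfies
\begin{equation}\label{eq_lyap}
 \Delta V_J\leq-\tfrac a8V_J+C .
\end{equation}
We write $V=V_{\{1,\dots,N\}}$; this function is proper on $\XD$.

\subsection{The maximum principle}

Let $\eta$ be a real $(1,1)$-form with $|\eta|\leq\delta$, and let $0\leq\lambda\leq\frac1{16}$. Consider the nonlocal operator
\[
 P_\lambda u=\Delta u-\lambda u-\langle\eta,dd^cGu\rangle_\omega,\qquad P=P_0 .
\]
By \eqref{eq_G}, $P$ annihilates constants and
\begin{equation}\label{eq_P}
 |PF-\Delta F|_{0,x}\leq C\delta\,|dF|_{0,x},\qquad|PF|_{0,x}\leq C\,|dF|_{1,x}.
\end{equation}
The nonlocal term has no sign, and \eqref{eq_P} bounds it only by the size of $du$. The point of the next result is that, at a minimum, it is bounded by the size of $P_\lambda u$.

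\begin{prop}\label{prop_mp}
Let $\delta$ be small enough. Let $u\geq0$ satisfy $u(x_0)=0$ and $|u|_{2,x_0}<\infty$, and set $A=|P_\lambda u|_{0,x_0}$. Then
\[
 P_\lambda u(x_0)\geq-C\delta A,\qquad\text{and}\qquad u\leq CA\,e^{Cd(x_0,\cdot)}.
\]
\end{prop}

\head{Proof}
Let $h=e^{\kappa r}$ and $W_K=u+Kh$. Call a number $K>8A$ \emph{good} if $|\Delta u|\leq\frac38W_K$ everywhere. All large $K$ are good.

Let $K$ be good. Then $|\Delta W_K|\leq\frac12W_K$. Harnack's inequality and $W^{2,p}$ estimates in the charts give $|dW_K|\leq CW_K$, hence $|du|\leq CW_K$. Moreover $(1-\Delta)(2W_K)\geq W_K\geq u$, so $0\leq Gu\leq2W_K$ by comparison. Schauder estimates for $(1-\Delta)Gu=u$ now yield
\begin{equation}\label{eq_good}
 |\langle\eta,dd^cGu\rangle_\omega|\leq C_0\delta\,W_K,
\end{equation}
with $C_0$ independent of $u$ and $K$. Take $C_0\delta\leq\frac1{16}$. Since $|P_\lambda u|\leq Ah\leq\frac18W_K$, we get
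\[
 |\Delta u|\leq\big(\lambda+C_0\delta+\tfrac18\big)W_K\leq\tfrac14W_K\leq\tfrac38W_{2K/3}.
\]
So every $K'>8A$ with $K'\geq\frac23K$ is good. By iteration, every $K>8A$ is good.

At $x_0$ we have $u=0$, $\Delta u\geq0$ and $W_K\leq CK$. The first assertion thus follows from \eqref{eq_good}, and the second from $|d\log W_K|\leq C$, on letting $K\to8A$. \cqfd

\section{Existence of constant scalar curvature metrics}\label{p2}

\subsection{Statement of the gradient estimate, and proof of Theorem \ref{thm_ex}}

Fix a finite-dimensional normed space of smooth closed forms representing $H^{1,1}(X,\R)$. Let $\theta$ be an element of small norm $\eps$, and set $\omega_X=\omega_K+\theta$. Given functions $\varphi,\psi$ on $\XD$, put
\[
 \omega=\omega_0+\theta+dd^c\varphi,\qquad\eta=\theta-dd^c\psi .
\]
For $0<\lambda\leq\frac1{16}$ we look for solutions, bounded at any order, of
\begin{equation}\label{eq_sys}
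 \omega^m=e^{\varphi+\psi}\omega_0^m,\qquad\tr_\omega\eta+\lambda\psi=0 .
\end{equation}
The first equation gives $\varrho(\omega)=-\omega+\eta$, so the second reads $\scal(\omega)=-m-\lambda\psi$. We measure a solution by
\[
 n=\eps+\sum_{i=1}^5\big(|\nabla^i\varphi|+|\nabla^i\psi|\big),\qquad A_J=\sup_{\XD}\frac n{V_J},\qquad A=A_\varnothing=\sup_{\XD}n .
\]
If $A$ is small, Part \ref{p1} applies to $\omega$ and $\eta$. The Omori-Yau maximum principle, applied to $\Delta\psi=\lambda\psi+\tr_\omega\theta$, gives
\begin{equation}\label{eq_lpsi}
 |\lambda\psi|+|\Delta\psi|\leq C\eps .
\end{equation}
The first equation of \eqref{eq_sys} can be written $\int_0^1\tr_{\omega_0+s(\omega-\omega_0)}(\theta+dd^c\varphi)\,ds=\varphi+\psi$. Schauder estimates for both equations then give, for all $k$ and uniformly in $\lambda$,
\begin{equation}\label{eq_high}
 \|\varphi+\psi\|_{C^0}+\|d\varphi\|_{C^k}+\|d\psi\|_{C^k}\leq C_kA .
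\end{equation}

\begin{prop}\label{prop_ap}
There are $\delta_1>0$ and $C_1\geq1$, independent of $\lambda$ and $\theta$, such that every solution of \eqref{eq_sys} with $A\leq\delta_1$ satisfies $A\leq C_1\eps$.
\end{prop}

\head{Proof of Theorem \ref{thm_ex}}
Assume $C_1\eps<\delta_1$ and fix $\lambda$. Let $S$ be the set of $s\in[0,1]$ such that \eqref{eq_sys}, with $s\theta$ in place of $\theta$, has a solution with $A\leq C_1\eps$. It contains $0$, and it is closed by \eqref{eq_lpsi} and \eqref{eq_high}. In view of Proposition \ref{prop_ap}, it is open as soon as the linearisation of \eqref{eq_sys} is invertible from $(C^{6,\alpha})^2$ to $(C^{4,\alpha})^2$. Up to signs, this linearisation is
\[
 (\dot\varphi,\dot\psi)\longmapsto\big((\Delta-1)\dot\varphi-\dot\psi,\ (\Delta-\lambda)\dot\psi+\langle\eta,dd^c\dot\varphi\rangle_\omega\big).
\]
Eliminating $\dot\varphi$, we have to invert $P_\lambda$.

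Let $v\in C^{6,\alpha}$ and $\gamma>0$. Let $B=\max(v-\gamma V)$, attained at $x_0$, and suppose $B>0$. Proposition \ref{prop_mp} for $B+\gamma V-v$, together with \eqref{eq_lyap} and \eqref{eq_P}, gives
\[
 -\lambda B-\tfrac a8\gamma V(x_0)+C\gamma+\|P_\lambda v\|_{C^0}\geq-C\delta\big(\lambda B+\gamma V(x_0)+\|P_\lambda v\|_{C^0}\big).
\]
Let $\gamma\to0$, and argue likewise with $-v$. For $\delta$ small we get $\lambda\|v\|_{C^0}\leq C\|P_\lambda v\|_{C^0}$. The nonlocal term has order zero, so Schauder estimates and interpolation give $\|v\|_{C^{6,\alpha}}\leq C_\lambda\|P_\lambda v\|_{C^{4,\alpha}}$. This estimate is uniform when $\eta$ is scaled down to $0$, and $\Delta-\lambda$ is invertible. Hence $P_\lambda$ is invertible, and $1\in S$.

Now let $\lambda\to0$, and fix a point $x_*$. By \eqref{eq_high}, $\psi-\psi(x_*)$ and $\varphi+\psi(x_*)$ converge in $C^\infty_{\rm loc}$ along a subsequence. The functions $\lambda\psi$ are bounded and their differentials tend to $0$, so we may assume that they converge to a constant. In the limit we obtain $\varphi,\psi$, possibly unbounded, which satisfy \eqref{eq_high} and
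\begin{equation}\label{eq_sys0}
 \omega^m=e^{\varphi+\psi}\omega_0^m,\qquad\tr_\omega\eta=\text{constant},\qquad A\leq C_1\eps .
\end{equation}
Thus $\omega$ has constant scalar curvature. As $d(x_*,\cdot)\leq C(1+\sum t_j)$, it is of Poincar\'e type and of class $[\omega_X]$, with potential $\Phi=\varphi_0-2\sum t_j+\varphi$. \cqfd

\subsection{Proof of Proposition \ref{prop_ap}}

We first differentiate the system along the dilations.

\begin{lem}\label{lem_jac}
Let $(\varphi,\psi)$ solve \eqref{eq_sys}, or \eqref{eq_sys0} with $\lambda=0$, and let $A$ be small. Then $(1-\Delta)Z_j\varphi=-Z_j\psi+E_j$, where for every $J$ not containing $j$,
\[
 |E_j|+|dE_j|+|P_\lambda Z_j\psi|\leq CA_{J\cup\{j\}}\,V_Je^{-at_j}.
\]
\end{lem}

\head{Proof}
In a chart, apply the holomorphic field $Z'$ to both equations:
\begin{align*}
 (\Delta-1)Z'\varphi-Z'\psi&=(\tr_{\omega_0}-\tr_\omega)\mathcal L_{Z'}\omega_0-\tr_\omega\mathcal L_{Z'}\theta,\\
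 (\Delta-\lambda)Z'\psi+\langle\eta,dd^cZ'\varphi\rangle_\omega&=\tr_\omega\mathcal L_{Z'}\theta-\langle\eta,\mathcal L_{Z'}(\omega_0+\theta)\rangle_\omega .
\end{align*}
By Lemma \ref{lem_Z}, the right-hand sides, and the errors made in replacing $Z'$ by $Z_j$, are bounded in $C^1$ by $Ce^{-2at_j}$ times the supremum of $n$ on the chart. Since $V_{J\cup\{j\}}\leq2V_Je^{at_j}$, they are bounded by $CA_{J\cup\{j\}}V_Je^{-at_j}$. This weight is temperate. It remains to substitute $Z_j\varphi=-GZ_j\psi+GE_j$ in the second equation and to use \eqref{eq_G}. \cqfd

The next lemma says that $Z_j\psi$ cannot be large deep in the $j$-th cusp unless $n$ is already large where $t_j$ is bounded. We prove it in the next section.

\begin{lem}\label{lem_bar}
If $A$ is small and $j\notin J$, then $|Z_j\psi|\leq CA_{J\cup\{j\}}V_J$.
\end{lem}

Suppose that Proposition \ref{prop_ap} fails. There is then a sequence of solutions, indexed by $\nu$, with $A\to0$ and $\eps/A\to0$. We prove that $A_J/A\to0$ for all $J$, by descending induction on $J$. For $J=\varnothing$ this is absurd.

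Assume the claim for all sets strictly containing $J$, and suppose that $A_J\geq2cA$ along a subsequence, with $c>0$. Choose $x_\nu$ with $n(x_\nu)\geq cAV_J(x_\nu)$. Then $V_J(x_\nu)\leq1/c$. So we may assume that $x_\nu$ tends to a point of $Y^\circ$, where $Y\subset D_I$ is a stratum, possibly $X$, with $I\cap J=\varnothing$.

Take limits along $Y$, centred at $t_I(x_\nu)$. By Lemma \ref{lem_Z}\textit{(c)}, $\omega_0$ and $\omega$ converge to the product of $2\sum_{j\in I}\varpi_j$ and a Poincar\'e type metric on $Y^\circ$. By \eqref{eq_high}, $(\psi-\psi(x_\nu))/A$ converges to a function $\psi_\infty$ with bounded gradient, and $(\varphi+\psi)/A$ to a bounded function $f_\infty$.

By \eqref{eq_lpsi}, $\psi_\infty$ is harmonic. By Lemma \ref{lem_bar} and the induction hypothesis, it does not depend on $\tau$. It is thus a harmonic function on the complete manifold $Y^\circ$. It grows at most linearly in the $t_l$, so it is $L^2$, hence constant. The first equation of \eqref{eq_sys} now gives $\Delta f_\infty=f_\infty$ in the limit, and $f_\infty=0$ by the Omori-Yau principle. Therefore $n(x_\nu)/A\to0$, which contradicts the choice of $x_\nu$. \cqfd

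\subsection{Main technical argument: proof of Lemma \ref{lem_bar}}

\head{A barrier}
Let $h_0=V_Je^{-a't_j}$ with $0<a'\leq a$. If $a'$ is small enough, \eqref{eq_lyap} gives
\[
 \Delta h_0\leq-\tfrac a{16}h_0+Ce^{-a't_j}.
\]
On $\{t_j\geq T_0\}$ we have $\Delta e^{-a't_j}\geq\frac{a'}4e^{-a't_j}$. Hence, for a large fixed $L$, the function $W=h_0+L(2-e^{-a't_j})$ satisfies
\[
 h_0+1\leq W\leq C(h_0+1),\qquad|dW|+|\nabla^2W|\leq Ch_0,
\]
and $\Delta W\leq-\frac a{16}h_0$ on $\{t_j\geq T_0\}$. After increasing $T_0$, we also have $\Delta V\leq-\frac a{16}V$ on this set.

\head{Comparison}
Write $A'=A_{J\cup\{j\}}$ and $v=\pm Z_j\psi$. For $\gamma>0$, let $B=\sup(v-\gamma V)/W$. It suffices to show that $B\leq CA'$ with $C$ independent of $\gamma$, since $W\leq CV_J$. We may assume $B>0$. As $v$ is bounded and $V$ is proper, $u=BW+\gamma V-v\geq0$ vanishes at some point $x_0$.

If $t_j(x_0)\leq T_0$, then $Bh_0(x_0)\leq v(x_0)\leq CA'V_J(x_0)$, and so $B\leq CA'$.

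If $t_j(x_0)>T_0$, suppose that $B\geq L'A'$ with $L'\geq1$, and consider the temperate function $h=B(h_0+\lambda)+\gamma V$. By \eqref{eq_P} and Lemma \ref{lem_jac}, $|P_\lambda u|\leq Ch$ everywhere, and
\[
 P_\lambda u(x_0)\leq\big(-\tfrac a{16}+C\delta+C/L'\big)h(x_0).
\]
On the other hand, Proposition \ref{prop_mp} gives $P_\lambda u(x_0)\geq-C\delta h(x_0)$. These are incompatible when $\delta$ is small and $L'$ is large. Hence $B\leq L'A'$ for a fixed $L'$. \cqfd

\section{Asymptotics at the crossings}\label{p3}

\subsection{Statement of the Hamilton-Jacobi property}

In this part $(\varphi,\psi)$ solves \eqref{eq_sys0} with $\eps$ small, and $Y\subset D_I$ is a stratum other than $X$. Set
\[
 \cK=\Big\{b\in(0,\infty)^I:\ \sum_j\frac2{b_j}\leq c_Y\Big\},\qquad\Gamma=\partial\cK,\qquad\xi_b=\Big(\frac2{b_j^2}\Big)_{j\in I}.
\]
The set $\cK$ is closed and strictly convex: for $b\in\Gamma$ and $p\in\cK$,
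\begin{equation}\label{eq_conv}
 \xi_b\cdot p\geq\xi_b\cdot b=c_Y,\quad\text{with equality only if }p=b .
\end{equation}

The cusp coefficients will be tracked by the function $\bb=(2+Z_j\psi)_{j\in I}$, which takes values in $[1,3]^I$. In any limit along $Y$, Lemmas \ref{lem_Z} and \ref{lem_jac} give $(1-\Delta)(-\nabla_\tau\Phi_\infty)=\bb_\infty$. By the Omori-Yau principle,
\begin{equation}\label{eq_hull}
 -\nabla_\tau\Phi_\infty\text{ lies in the closed convex hull of the values of }\bb_\infty .
\end{equation}
Suppose that $-\nabla_\tau\Phi_\infty$ is a constant $b$. The limit metric is then the product of $\sum b_j\varpi_j$ and a Poincar\'e type metric of class $[\omega_X]|_Y$ on $Y^\circ$, whose scalar curvature is the constant $\sbar_X+\sum2/b_j$. By uniqueness this metric is $\omega_Y=\omega_X|_Y+dd^c\Phi_Y$. Thus, in this case,
\begin{equation}\label{eq_prod}
 b\in\Gamma\qquad\text{and}\qquad\Phi_\infty=-b\cdot\tau+\Phi_Y+\text{constant}.
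\end{equation}

Let $O\subset\R^I$ be open, $T^\nu\in\R^I$ and $R_\nu\to\infty$. Assume that for $y$ in any compact subset of $O$, the coordinates of $T^\nu+R_\nu y$ are eventually at least $cR_\nu$, for some $c>0$. A \emph{blow-down} is a locally uniform limit on $O$,
\[
 u(y)=\lim_\nu R_\nu^{-1}\big[C_\nu-\Phi\big(x_Y(T^\nu+R_\nu y)\big)\big],\qquad C_\nu\in\R .
\]
It is a Lipschitz function. For $y\in O$, let $\Lambda(y)$ be the set of subsequential limits of $\bb(x_\nu)$, where $x_\nu$ tends to a point of $Y^\circ$ and $(t_I(x_\nu)-T^\nu)/R_\nu\to y$. This set is not empty.

\begin{prop}\label{prop_hj}
Every blow-down $u$ has the following properties.
\begin{enumerate}[(a)]
\item $\nabla u\in\cK$ almost everywhere.
\item If $\zeta$ is $C^1$ and $u-\zeta$ has a local maximum at $y_0\in O$, then $\nabla\zeta(y_0)$ is not interior to $\cK$. In particular $\nabla u\in\Gamma$ almost everywhere.
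\item $\Lambda(y_0)\subset\partial u(y_0)$ for every $y_0\in O$.
\end{enumerate}
\end{prop}

Points \textit{(a)} and \textit{(b)} say that $u$ is a viscosity solution of \eqref{eq_HJ}. Point \textit{(c)} recovers the geometry at unit scale from $u$.

\subsection{Proof of Theorem \ref{thm_as}}

For $y\in\R_+^I$, the Cauchy-Schwarz inequality gives
\[
 \ell(y):=\inf_{b\in\cK}b\cdot y=\frac2{c_Y}\Big(\sum_j\sqrt{y_j}\Big)^2 .
\]
In the open orthant, $\nabla\ell\in\Gamma$. For $b\in\Gamma$, one has $b\cdot y=\ell(y)$ exactly when $y$ is a multiple of $\xi_b$.

\begin{lem}\label{lem_hl}
Let $\Omega=\R^{I\backslash I_0}\times\R_+^{I_0}$ with $I_0\neq\varnothing$. Let $u$ be Lipschitz on $\Omega$ and satisfy (a) and (b) in its interior. Then at every interior point $y$,
\[
 u(y)=\max\big\{u(y')+\ell(y-y'):\ y'\in\partial\Omega,\ y'\leq y\big\}.
\]
In particular, if $u(y)=b\cdot y$ on $\partial\Omega$ with $b\in\Gamma$, the same holds on $\Omega$.
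\end{lem}

\head{Proof}
By \textit{(a)},
\begin{equation}\label{eq_dom}
 u(y)\geq u(y')+\ell(y-y')\quad\text{whenever }y'\leq y .
\end{equation}
Let $y$ be an interior point where $b=\nabla u(y)$ exists and lies in $\Gamma$. For $\gamma,L>0$, maximise $u(y')+(1+\gamma)\ell(y-y')$ over the $y'\in\Omega$ with $y'\leq y$ and $\sum(y_j-y_j')\leq L$. The maximum is not at $y$, as one sees by moving in the direction $-\xi_b$.

Suppose that a maximiser $y'$ is interior to $\Omega$ and has $\sum(y_j-y_j')<L$. All coordinates of $y-y'$ are then positive, because $u$ is Lipschitz and the square root has infinite slope at $0$. Now \textit{(b)} is contradicted, since $(1+\gamma)\nabla\ell$ is interior to $\cK$.

Letting $\gamma\to0$, we find a point $y'$ giving equality in \eqref{eq_dom}, with either $y'\in\partial\Omega$ or $\sum(y_j-y'_j)=L$. By \eqref{eq_dom}, equality holds along the whole segment from $y'$ to $y$. So $b\cdot(y-y')=\ell(y-y')$, and $y-y'$ is a multiple of $\xi_b$. The coordinates of $\xi_b$ are bounded above and below in terms of $c_Y$ and the Lipschitz constant. For $L$ large, locally uniformly in $y$, this forces $y'\in\partial\Omega$. The formula follows for almost every $y$, and then for every $y$ by continuity. \cqfd

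\head{The potential}
Any sequence $R_\nu\to\infty$ has a subsequence along which, for all strata $Y$, the functions $-R_\nu^{-1}\Phi(x_Y(R_\nu\,\cdot))$ converge locally uniformly on $\R_+^I$. The limits vanish at $0$, and they agree on faces by Section \ref{s_an}. By Proposition \ref{prop_hj} and Lemma \ref{lem_hl}, they satisfy \eqref{eq_u}, so they are the $u_Y$. This proves \textit{(i)}.

\head{Interior directions}
Let $e$ be interior. Apply Proposition \ref{prop_hj}\textit{(c)} at $e$ to the blow-down $u_Y$, centred at $0$ and of scale $|T^\nu|$. All values of $\bb_\infty$ lie in $\Lambda(e)\subset\partial u_Y(e)$, and \eqref{eq_hull} gives \textit{(iii)}. With \eqref{eq_prod}, this also gives \textit{(ii)} for interior $e$.

\head{Boundary directions}
Let $u_Y$ be $C^1$ near $e$, and $b=\nabla u_Y(e)\in\Gamma$. We prove by induction on $|I|$ that every limit centred at $T^\nu$ has $-\nabla_\tau\Phi_\infty=b$. Only the case $e\in\partial\R_+^I$ remains, and it does not occur when $|I|=1$.

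Put $R_\nu=\min_jT_j^\nu=o(|T^\nu|)$. After extraction, $T_j^\nu/R_\nu$ has a finite limit for $j$ in a nonempty proper subset $I_0$ of $I$, and tends to $\infty$ for the other $j$. Note that $e_j=0$ for $j\in I_0$. Let $\hat T^\nu$ be $T^\nu$ with its $I_0$-coordinates replaced by $0$. After a further extraction,
\[
 R_\nu^{-1}\big[\Phi(x_Y(\hat T^\nu))-\Phi(x_Y(\hat T^\nu+R_\nu y))\big]\longrightarrow u(y)
\]
locally uniformly on $\Omega=\R^{I\backslash I_0}\times\R_+^{I_0}$.

Fix $j\in I_0$, and let $Y'$ be the component of $D_{I\backslash\{j\}}$ containing $Y$. On the face $\{y_j=0\}$ we may replace $x_Y$ by $x_{Y'}$. For $y$ in a compact subset of the open face, $\hat T^\nu+R_\nu y$ has direction tending to $e$, and its coordinates in $I\backslash\{j\}$ tend to $\infty$. The induction hypothesis for $Y'$ shows that $u(y)=b\cdot y$ on this face. By Lemma \ref{lem_hl}, $u(y)=b\cdot y$ on $\Omega$. We conclude by \eqref{eq_hull} and Proposition \ref{prop_hj}\textit{(c)}, applied at the interior point $\lim(T^\nu-\hat T^\nu)/R_\nu$. \cqfd

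\subsection{Proof of Proposition \ref{prop_hj}}

All three points come from one lemma, which is proved in the next section.

\begin{lem}\label{lem_key}
Let $B\Subset O$ be a ball and $\zeta\in C^\infty(\overline B)$. Let $q(b)=\vartheta|b-b_*|^2$ with $\vartheta>0$ and $b_*\in\R^I$, and let $\bar q$ be the maximum of $q$ on $[1,3]^I$. Suppose that $y_0\in B$ satisfies
\[
 (u-\zeta)(y_0)>\bar q+\max_{\partial B}(u-\zeta),
\]
and let $b^0\in\Lambda(y_0)$. Then there are $y\in B$ and $b\in\Gamma\cap[1,3]^I$ such that
\[
 q(b)+(u-\zeta)(y)\geq q(b^0)+(u-\zeta)(y_0)\qquad\text{and}\qquad\xi_b\cdot\nabla\zeta(y)\leq c_Y .
\]
\end{lem}

\head{Point (b)}
By the usual approximation, we may assume that $\zeta$ is smooth and that $y_0$ is a strict maximum on a small closed ball. Apply the lemma and let $\vartheta\to0$. Then $y\to y_0$, and we get $b\in\Gamma$ with $\xi_b\cdot\nabla\zeta(y_0)\leq c_Y$. By \eqref{eq_conv}, $\nabla\zeta(y_0)$ is not interior to $\cK$. The last assertion of \textit{(b)} follows from this and \textit{(a)}, as $u$ is touched from above by a $C^1$ function at each point of differentiability.

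\head{Point (a)}
Fix $y_0$, $b^0\in\Lambda(y_0)$, $b_*\in\R^I$ and a small $\rho>0$. Let $\mathcal C_\rho$ be the closed convex hull of the essential range of $\nabla u$ on $B(y_0,2\rho)$. For $\vartheta<\frac12$, let $u_\vartheta$ be a mollification of $u$ with $|u-u_\vartheta|\leq\vartheta^2$ and $\nabla u_\vartheta\in\mathcal C_\rho$ on $B=B(y_0,\rho)$. The lemma applies to
\[
 \zeta=u_\vartheta+\vartheta L|y-y_0|^2,\qquad\text{where }L\rho^2=1+\max_{[1,3]^I}|\cdot-b_*|^2 .
\]
It gives $|b-b_*|^2\geq|b^0-b_*|^2-2\vartheta$ and $\xi_b\cdot\nabla u_\vartheta(y)\leq c_Y+\cO(\vartheta)$. Letting $\vartheta\to0$, we obtain $b\in\Gamma\cap[1,3]^I$ and $p\in\mathcal C_\rho$ with
\begin{equation}\label{eq_far}
 |b-b_*|\geq|b^0-b_*|\qquad\text{and}\qquad\xi_b\cdot p\leq c_Y .
\end{equation}
Now if a compact set contains, for every $b_*$, a point at least as far from $b_*$ as $b^0$ is, then $b^0$ lies in its convex hull: otherwise, send $b_*$ to infinity along the normal to a separating hyperplane. Hence $\Lambda(y_0)\subset\cK$, for every $y_0$.

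Since $-\Phi=2\sum t_j+\psi+\cO(1)$, the function $u$ is also, up to constants, the limit of $R_\nu^{-1}(2\sum t_j+\psi)(x_Y(T^\nu+R_\nu y))$. The gradients of these functions are $\bb+o(1)$, and their distance to $\cK$ tends to $0$ locally uniformly. As $\cK$ is closed and convex, \textit{(a)} follows.

\head{Point (c)}
By \textit{(a)}, $\mathcal C_\rho\subset\cK$. In \eqref{eq_far}, inequality \eqref{eq_conv} therefore forces $b=p\in\mathcal C_\rho$. The separation argument now gives $b^0\in\mathcal C_\rho$. It remains to let $\rho\to0$. \cqfd

\subsection{Main technical argument: proof of Lemma \ref{lem_key}}

\head{An auxiliary function}
Adding a constant to $\zeta$, we assume that $u-\zeta<0$ on $\partial B$ and $(u-\zeta)(y_0)>\bar q$. Choose $\chi\in C_c^\infty(B,[0,1])$ equal to $1$ near $\{u\geq\zeta\}$, and $\varsigma\in C_c^\infty(\R)$ equal to the identity near $u(\overline B)$.

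Let $J$ be the complement of $I$, and fix a small $\gamma>0$. There is $\tilde\Phi\in C^\infty(X)$ such that
\begin{equation}\label{eq_corr}
 |d(\tilde\Phi-\Phi_Y)|+|\nabla^2(\tilde\Phi-\Phi_Y)|\leq\gamma^2V_J\quad\text{on }Y^\circ .
\end{equation}
Indeed, multiply $\Phi_Y$ by a cut-off function of $L^{-1}\sum_{l\in J}t_l$, and extend the result smoothly to $X$. The left-hand side of \eqref{eq_corr} is bounded independently of $L$ and vanishes where $\sum_Jt_l\leq L$, so a large $L$ will do.

On a neighbourhood of $Y$ whose closure avoids the other components of $D_I$, set
\[
 y_\nu=\frac{t_I-T^\nu}{R_\nu},\qquad\Theta_\nu=R_\nu\,\chi(y_\nu)\Big[\varsigma\Big(\frac{C_\nu-\Phi+\tilde\Phi}{R_\nu}\Big)-\zeta(y_\nu)\Big].
\]
For $\nu$ large, $\Theta_\nu$ extends by zero to a smooth function on $\XD$. Its first and second derivatives are bounded independently of $\nu$. Consider
\[
 F_\nu=q(\bb)+R_\nu^{-1}(\Theta_\nu-\gamma V_J).
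\]
By the definition of $\Lambda(y_0)$, along a subsequence,
\begin{equation}\label{eq_sup}
 \liminf_\nu\ \sup F_\nu\geq q(b^0)+(u-\zeta)(y_0)>\bar q .
\end{equation}
Off the support of $\Theta_\nu$ we have $F_\nu\leq\bar q$, and $V_J$ is proper on this support. So $F_\nu$ attains its maximum at a point $x_\nu$ of the support. In particular $t_j(x_\nu)\geq cR_\nu$ for $j\in I$.

\head{Use of the maximum principle}
Let $e_\nu=\nabla q(\bb(x_\nu))$. As $q$ is convex,
\[
 U_\nu=\gamma V_J-\Theta_\nu-R_\nu\,e_\nu\cdot\bb
\]
has a global minimum at $x_\nu$. Lemma \ref{lem_jac} gives
\[
 R_\nu\,|P(e_\nu\cdot\bb)|_{0,x_\nu}=\cO\Big(R_\nu\sum_{j\in I}e^{-at_j(x_\nu)}\Big)=o(1).
\]
Apply Proposition \ref{prop_mp} to $U_\nu-U_\nu(x_\nu)$, and estimate $PV_J$ by \eqref{eq_lyap} and \eqref{eq_P}. For $\delta$ small we obtain
\begin{equation}\label{eq_main}
 \tfrac a{16}\gamma V_J(x_\nu)+P\Theta_\nu(x_\nu)\leq\tfrac12|P\Theta_\nu|_{0,x_\nu}+C\gamma+o(1).
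\end{equation}
Neither $C$ nor the smallness required of $\delta$ depends on $\gamma$, $\zeta$ or $q$.

By \eqref{eq_P}, $P\Theta_\nu$ is bounded independently of $\nu$. Hence $V_J(x_\nu)$ is bounded. After extraction, $x_\nu$ tends to a point of $Y^\circ$, $y_\nu(x_\nu)\to y$ and $\bb(x_\nu)\to b$. Then
\[
 F_\nu(x_\nu)\longrightarrow q(b)+\chi(y)(u-\zeta)(y).
\]
By \eqref{eq_sup}, $(u-\zeta)(y)>0$. So $\chi=1$ near $y$, and the first inequality of the lemma holds.

\head{The limit at $x_\nu$ is a product}
The norms $|PU_\nu|_{0,x_\nu}$ are now bounded. By the second assertion of Proposition \ref{prop_mp}, $U_\nu-U_\nu(x_\nu)$ is bounded on each ball of fixed radius around $x_\nu$. The inequality $F_\nu\leq F_\nu(x_\nu)$ reads
\[
 \vartheta\,|\bb-\bb(x_\nu)|^2\leq R_\nu^{-1}\big(U_\nu-U_\nu(x_\nu)\big).
\]
Hence $\bb_\infty\equiv b$ in any limit centred at $t_I(x_\nu)$. By \eqref{eq_hull} and \eqref{eq_prod}, $b\in\Gamma$, the limit metric is $\sum b_j\varpi_j+\omega_Y$, and $\Phi_\infty=-b\cdot\tau+\Phi_Y$ up to a constant.

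\head{Computation of $P\Theta_\nu$}
Observe that uniformly bounded tensors which tend to $0$ on all balls of fixed radius around $x_\nu$ tend to $0$ for $|\cdot|_{0,x_\nu}$. Let $j\in I$. From $Gt_j=t_j+G\Delta t_j$ we get
\[
 Pt_j=\Delta t_j-\langle\eta,dd^ct_j\rangle_\omega-\langle\eta,dd^cG\Delta t_j\rangle_\omega .
\]
In the limit, $dd^ct_j$ becomes $-\varpi_j$, and $\eta=\varrho(\omega)+\omega$ becomes the sum of $\sum(b_i-2)\varpi_i$ and a form on $Y^\circ$. So $\Delta t_j$ converges to the constant $-1/b_j$, and the last term tends to $0$ by \eqref{eq_G}. Therefore, for the norm $|\cdot|_{0,x_\nu}$,
\[
 Pt_j\longrightarrow-\frac1{b_j}+\frac{b_j-2}{b_j^2}=-\frac2{b_j^2}.
\]

On balls of fixed radius around $x_\nu$, we eventually have $\Theta_\nu=C_\nu-\Phi+\tilde\Phi-R_\nu\zeta(y_\nu)$. Hence $\Theta_\nu-(b-\nabla\zeta(y))\cdot t_I$ converges, up to constants, to $\tilde\Phi-\Phi_Y$. Put
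\[
 \mu=\xi_b\cdot(\nabla\zeta(y)-b)=\xi_b\cdot\nabla\zeta(y)-c_Y .
\]
By \eqref{eq_P} and \eqref{eq_corr}, $|P\Theta_\nu-\mu|_{0,x_\nu}\leq C\gamma^2V_J(x_\nu)+o(1)$. Insert this in \eqref{eq_main}. For $\gamma$ small the terms in $V_J(x_\nu)$ are absorbed, and we are left with $\mu\leq\frac12|\mu|+C\gamma$. Thus $\mu\leq2C\gamma$.

The pair $(y,b)$ depends on $\gamma$, but it stays in the compact set $\{u\geq\zeta\}\times(\Gamma\cap[1,3]^I)$. Any limit point as $\gamma\to0$ satisfies both inequalities of the lemma. \cqfd

\subsection{Application to product asymptotics}

\head{Proof of Corollary \ref{cor}}
Suppose that $\omega$ is asymptotically a product, with coefficients $a_j$. Computing the scalar curvature of a limit along $Y$, as for \eqref{eq_prod}, gives $c_Y=\sum_{j\in I}2/a_j$ for every stratum. Hence $c_Y=\sum_{j\in I}c_{D_j}$.

Conversely, assume this relation and set $a_j=2/c_{D_j}$. Then $(a_j)_{j\in I}\in\Gamma$ for each $Y$, and \eqref{eq_u} gives $u_Y(t)=\sum a_jt_j$ by induction on $|I|$. Theorem \ref{thm_as}\textit{(ii)} now applies in every direction, so $\omega$ is asymptotically a product.

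For the last assertion, let $X=\mathbb P^1\times\mathbb P^1$, with fibre classes $F_1$ and $F_2$. Let $D$ consist of three fibres of each ruling and of a smooth curve $\Sigma\in|F_1+F_2|$ avoiding their nine intersection points. Then $K_X+D=2F_1+2F_2$ is ample. For $[\omega_X]=2\pi(p_1F_1+p_2F_2)$ we find
\[
 c_{F_1}=\frac2{p_1},\quad c_{F_2}=\frac2{p_2},\quad c_{\rm point}=\frac2{p_1}+\frac2{p_2},\quad c_\Sigma=c_{\rm point}-\frac4{p_1+p_2}.
\]
Additivity holds at the points $F_1\cap F_2$. At the points $F_i\cap\Sigma$,
\[
 c_{\rm point}-c_{F_i}-c_\Sigma=\frac4{p_1+p_2}-\frac2{p_i},
\]
which is nonzero as soon as $p_1\neq p_2$. \cqfd

\head{Double crossings}
Let $Y$ be a component of $D_1\cap D_2$. Write $c=c_Y$ and $c_j=c_{D_j}$; near the K\"ahler-Einstein class, $c>c_1$ and $c>c_2$. Put
\[
 b^1=\Big(\frac2{c_1},\frac2{c-c_1}\Big),\quad b^2=\Big(\frac2{c-c_2},\frac2{c_2}\Big),\quad r_1=\Big(\frac{c-c_1}{c_1}\Big)^2,\quad r_2=\Big(\frac{c_2}{c-c_2}\Big)^2 .
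\]
In \eqref{eq_u}, the supremum over the first axis is $b^1\cdot t$ if $t_2\leq r_1t_1$, and $\ell(t)$ otherwise. Over the second axis it is $b^2\cdot t$ if $t_2\geq r_2t_1$, and $\ell(t)$ otherwise.

If $c<c_1+c_2$, then $r_1<r_2$ and
\[
 u_Y(t)=\begin{cases}b^1\cdot t&\text{if }t_2\leq r_1t_1,\\ \frac2c\big(\sqrt{t_1}+\sqrt{t_2}\big)^2&\text{if }r_1t_1\leq t_2\leq r_2t_1,\\ b^2\cdot t&\text{if }t_2\geq r_2t_1.\end{cases}
\]
This function is $C^1$ off the origin. All limits of $\omega$ along $Y$ are products, and their coefficients sweep out the arc of $\Gamma$ from $b^1$ to $b^2$. This is the fan.

If $c>c_1+c_2$, then $u_Y(t)=\max(b^1\cdot t,\,b^2\cdot t)$. This is the shock. Away from the ray $\{b^1\cdot t=b^2\cdot t\}$, the limits are products with coefficients $b^1$ or $b^2$. Along this ray, Theorem \ref{thm_as}\textit{(iii)} shows that they are travelling waves:
\[
 \Phi_\infty=-b^1\cdot\tau+g\big((b^1-b^2)\cdot\tau,\,z'\big)
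\]
for some function $g$. By the intermediate value theorem, $T^\nu$ can be chosen so that $-\nabla_\tau\Phi_\infty$ takes the value $\frac12(b^1+b^2)$. This point is not on $\Gamma$, so by \eqref{eq_prod} such a wave has nonconstant slope.

In the example above, with $p_1>p_2$ and $p_1/p_2$ close to $1$, a single metric displays all three regimes: product asymptotics at $F_1\cap F_2$, a shock at $F_1\cap\Sigma$, and a fan at $F_2\cap\Sigma$.

\begin{rmk}\label{rmk}\upshape
Proposition \ref{prop_mp} can fail far from the Einstein case. On the product $\sum b_j\varpi_j$, one has $Pe^{ik\cdot\tau}=0$ exactly when
\[
 \Big(\sum_jq_j/b_j\Big)^2=2\sum_jq_j/b_j^2,\qquad\text{where }q_j=-k_j^2-ik_j .
\]
Take four factors, $b=(s,1,1,1)$ and $k=(s^2x,y,y,y)$. At $s=0$ the equation becomes $9y^4-3y^2=0$ and $x=-9y^3-3y$, which has a nondegenerate solution with $y=1/\sqrt3$. So for small $s>0$ the kernel of $P$ contains nonconstant periodic functions.
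\end{rmk}

\begin{thebibliography}{99}\small
\bibitem{aoi} T. Aoi, \emph{A conical approximation of constant scalar curvature K\"ahler metrics of Poincar\'e type}, arXiv:2210.11862.
\bibitem{aas} V. Apostolov, H. Auvray, L. M. Sektnan, \emph{Extremal K\"ahler Poincar\'e type metrics on toric varieties}, arXiv:1711.08424.
\bibitem{auv1} H. Auvray, \emph{The space of Poincar\'e type K\"ahler metrics on the complement of a divisor}, J. Reine Angew. Math. 722 (2017); arXiv:1109.3159.
\bibitem{auv2} H. Auvray, \emph{Metrics of Poincar\'e type with constant scalar curvature: a topological constraint}, J. London Math. Soc. 87 (2013); arXiv:1110.4548.
\bibitem{auv3} H. Auvray, \emph{Asymptotic properties of extremal K\"ahler metrics of Poincar\'e type}, Proc. London Math. Soc. 115 (2017); arXiv:1401.0123.
\bibitem{auv4} H. Auvray, \emph{Note on Poincar\'e type K\"ahler metrics and Futaki characters}, arXiv:1401.0128.
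\bibitem{che} X. Chen, \emph{The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
\bibitem{cc} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem{cl} M. G. Crandall, P.-L. Lions, \emph{Viscosity solutions of Hamilton-Jacobi equations}, Trans. Amer. Math. Soc. 277 (1983).
\bibitem{eva} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh A 111 (1989).
\bibitem{fen} Y. Feng, \emph{A gluing construction of constant scalar curvature K\"ahler metrics of Poincar\'e type}, arXiv:2405.11952.
\bibitem{kob} R. Kobayashi, \emph{K\"ahler-Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).
\bibitem{ls} C. LeBrun, S. R. Simanca, \emph{Extremal K\"ahler metrics and complex deformation theory}, Geom. Funct. Anal. 4 (1994).
\bibitem{lpv} P.-L. Lions, G. Papanicolaou, S. R. S. Varadhan, \emph{Homogenization of Hamilton-Jacobi equations}, preprint (1987).
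\bibitem{ps} M. Pr\"ahofer, H. Spohn, \emph{Current fluctuations for the totally asymmetric simple exclusion process}, in: In and out of equilibrium, Birkh\"auser (2002).
\bibitem{rz} F. Rochon, Z. Zhang, \emph{Asymptotics of complete K\"ahler metrics of finite volume on quasiprojective manifolds}, Adv. Math. 231 (2012).
\bibitem{ros} H. Rost, \emph{Non-equilibrium behaviour of a many particle process: density profile and local equilibria}, Z. Wahrsch. Verw. Gebiete 58 (1981).
\bibitem{sch} G. Schumacher, \emph{Asymptotics of K\"ahler-Einstein metrics on quasi-projective manifolds and an extension theorem on holomorphic maps}, Math. Ann. 311 (1998).
\bibitem{sek} L. M. Sektnan, \emph{Blowing up extremal Poincar\'e type manifolds}, Math. Res. Lett. 30 (2023).
\bibitem{sze} G. Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, PhD thesis, Imperial College London (2006).
\bibitem{tam} L.-F. Tam, \emph{Exhaustion functions on complete manifolds}, in: Recent advances in geometric analysis, Adv. Lect. Math. 11 (2010).
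\bibitem{ty} G. Tian, S.-T. Yau, \emph{Existence of K\"ahler-Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry}, in: Mathematical aspects of string theory, World Scientific (1987).
\bibitem{tz} G. Tian, K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.
\bibitem{tru} A. Trusiani, \emph{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{wu} D. Wu, \emph{Higher canonical asymptotics of K\"ahler-Einstein metrics on quasi-projective manifolds}, Comm. Anal. Geom. 14 (2006).
\end{thebibliography}

\end{document}
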